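\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\fe}{\mathfrak e}
\newcommand{\hyp}{\Omega\mathcal M_g(2g-2)^{\mathrm{hyp}}}
\newcommand{\hyptwo}{\Omega\mathcal M_g(g-1,g-1)^{\mathrm{hyp}}}
\numberwithin{equation}{section}

\title[Teichm\"uller curves in the hyperelliptic components]
{Non-arithmetic Teichm\"uller curves in the hyperelliptic components}
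\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the non-arithmetic Teichm\"uller curves in $\hyp$ and $\hyptwo$, in every genus and for every trace field. Each of them is generated by a cover of a Veech surface of genus two or of a regular polygon surface. For $g>2$, the only primitive ones come from the double regular $(2g+1)$-gon, the regular $4g$-gon and the regular $(4g+2)$-gon.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(X,\omega)$ be a Veech surface of genus $g$, with Teichm\"uller curve $C$ and trace field $K$. The curve is \emph{arithmetic} if $K=\Q$, and then $X$ covers a torus \cite{GJ}. It is \emph{primitive} if $(X,\omega)$ is not a translation cover of a surface of smaller genus. It is \emph{algebraically primitive} if $[K:\Q]=g$, which is a much stronger condition.

We work in the hyperelliptic components $\hyp$ and $\hyptwo$. In genus two, the primitive curves are the Weierstrass curves of non-square discriminant and the curve of the regular decagon \cite{Cal,McM03,McM05,McM06}. For each $g>2$, Apisa \cite{Api18,Api19} proved that these components contain finitely many primitive curves; related finiteness theorems are in \cite{Mol08,MW,BHM,EFW}. Explicit lists have been obtained for algebraically primitive curves. Winsor \cite{Win} treated $\Omega\mathcal M_3(2,2)^{\mathrm{hyp}}$, and Lee treated $\hyptwo$ for $g\ge3$ \cite{Lee2} and $\hyp$ for $g\ge5$ \cite{Lee1}. We remove the hypothesis of algebraic primitivity and the restriction on the genus.

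\begin{theorem}\label{thm:classification}
Let $g\ge2$. Every non-arithmetic Teichm\"uller curve in $\hyp$ or $\hyptwo$ is generated by a translation cover, branched only over the zeros, of one of the following:
\begin{enumerate}
\item a non-arithmetic Veech surface of genus two;
\item the double regular $n$-gon $(y^2=x^n-1,\ dx/y)$, with $n\ge5$ odd;
\item the regular $2n$-gon $(y^2=x(x^n-1),\ dx/y)$, with $n\ge4$.
\end{enumerate}
\end{theorem}

Conversely, the polygon surfaces are Veech surfaces \cite{Vee89,Vee92}, and a cover branched only over the zeros has a commensurable Veech group and the same trace field \cite{GJ}.

\begin{corollary}\label{cor:primitive}
Let $g>2$.
\begin{enumerate}
\item The primitive Teichm\"uller curves in $\hyp$ are those of the double regular $(2g+1)$-gon and the regular $4g$-gon. The only one in $\hyptwo$ is that of the regular $(4g+2)$-gon.
\item The first and third of these are algebraically primitive exactly when $2g+1$ is prime, and the second exactly when $g$ is a power of two.
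\item Every other $\mathrm{GL}_2^+(\R)$-orbit in these components is dense or lies in a locus of branched covers.
\end{enumerate}
\end{corollary}

Parts (1) and (2) contain the theorems of \cite{Lee1,Lee2}, together with the cases $g=3,4$ left open in \cite{Lee1}. Part (3) completes Apisa's description of the orbit closures. We make no claim about the classification of arithmetic curves.

\subsection{Strategy of proof}
As in \cite{BHM,Lee1,Lee2}, we use the Harder--Narasimhan filtration of Yu--Zuo \cite{YZ} to control the Galois conjugate eigenforms. Those papers then study the cusps. We use a single Galois conjugate, and study instead an interior point where the derivative of its period map vanishes. The zeros of this derivative also appear in the computation of Lyapunov exponents in \cite{BM,MZ}.
\begin{itemize}
\item In Section~\ref{sec:HN}, a count of poles shows that two Hessians on the family are orthogonal. This gives a system of differential equations.
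\item In Section~\ref{sec:critical}, we solve the system to leading order at a critical point of the period map.
\item In Section~\ref{sec:polygons}, we obtain two cases. In the first, the variables separate and we find a regular polygon.
\item In Section~\ref{sec:two}, we show that the second case gives a cover of genus two, and we conclude.
\end{itemize}

\subsection{The family over the Teichm\"uller disk}
Fix a non-arithmetic curve $C$ in one of the two components. Its Teichm\"uller disk is a family
\[
X_\tau:\ y^2=f(x,\tau),\qquad \omega=dx/y,\qquad N=\deg_x f\in\{2g+1,2g+2\},
\]
in which $[\omega]=\mathbf a+\tau\mathbf b$ in relative cohomology. Here $\mathbf a,\mathbf b$ are flat classes with nonzero intersection number. The zeros of $\omega$ lie at $x=\infty$. We work over a small disk $U\subset\HH$, on which $f$ has holomorphic coefficients, and we shrink $U$ when convenient. Let $\cX$ be the affine surface $y^2=f$ over $U$, and let $\iota$ be the hyperelliptic involution.

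Fix a point $\infty$ at infinity and put $z=\int_\infty\omega$. The branches of $(z,\tau)$ are local coordinates on $\cX$. Changes of branch and $\iota$ act by maps $z\mapsto\pm z+a+b\tau$. Subscripts $z,\tau$ denote partial derivatives in these coordinates, and a subscript $x$ denotes the derivative along a fiber. A \emph{polynomial} is a polynomial in $x$ whose coefficients depend on $\tau$, unless we say otherwise. A holomorphic $\iota$-invariant function on $\cX$ of polynomial growth is a polynomial.

\begin{proposition}[M\"oller]\label{prop:Moller}
\leavevmode
\begin{enumerate}
\item The variation of Hodge structure on $H^1(X_\tau,\R)$ is an orthogonal sum $\bigoplus_\sigma\LL_\sigma\oplus\mathbb M$, where $\sigma$ runs over the embeddings of $K$. The $\LL_\sigma$ have rank two and are the Galois conjugates of the summand containing $\omega$ \cite{Mol06a}.
\item The difference of two zeros of $\omega$ is torsion in the factor of the Jacobian defined by $\bigoplus\LL_\sigma$ \cite[\S3]{Mol06b}. Thus the relative period of a holomorphic form in $\LL_\sigma$ is a fixed rational combination of its absolute periods.
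\end{enumerate}
\end{proposition}

Since $K\ne\Q$, we may fix $\sigma\neq\mathrm{id}$. We write $\LL=\LL_\sigma$.

\section{Consequences of the Harder--Narasimhan filtration}\label{sec:HN}

\subsection{Flat primitives}

\begin{proposition}\label{prop:HN}
There is an integer $1\le d\le g-1$ with the following properties.
\begin{enumerate}
\item For every $\tau$, the holomorphic line of $\LL$ is spanned by $Q\omega$, where $Q$ is a polynomial of degree exactly $d$.
\item Each class in $\LL\otimes\C$ is represented by a unique differential of the second kind $\widetilde Q\omega$ with $\deg\widetilde Q\le N-2-d$. Equality holds if the class is not holomorphic.
\item The period map of $\LL$ is nonconstant and has a critical point in $\HH$.
\end{enumerate}
\end{proposition}

\begin{proof}
Pass to a finite cover of $C$ with unipotent local monodromy. By \cite[Proposition~5.5 and Theorem~5.6]{YZ}, the spaces $V_j=\langle\omega,x\omega,\dots,x^{j-1}\omega\rangle$ extend to the Harder--Narasimhan filtration of the Hodge bundle, with strictly decreasing slopes; see also \cite[Proposition~2.1]{Lee1} and \cite[Proposition~2.1]{Lee2}. The projection to $\LL$ is an endomorphism of the Hodge bundle, so it preserves this filtration. Hence for some $d\ge1$ the holomorphic line of $\LL$ lies in $V_{d+1}$, and $V_d$ lies in $\LL^\perp$. This gives (1).

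Every cohomology class has a unique representative of the second kind $\widetilde Q\omega$ with $\deg\widetilde Q\le N-2$. Let $j\le g-1$ and $\deg\widetilde Q\le N-2-j$. The residue formula at infinity shows that the pairing with $x^j\omega$ is a nonzero multiple of the coefficient of $x^{N-2-j}$ in $\widetilde Q$. Since $\LL\perp V_d$, we obtain (2).

Let $\mathcal L$ and $\mathcal L_\sigma$ be the line bundles spanned by $\omega$ and $Q\omega$. The derivative of the period map is a section of $\mathcal L_\sigma^{-2}\otimes\Omega^1(\log)\cong\mathcal L_\sigma^{-2}\otimes\mathcal L^2$, which has positive degree. It does not vanish at the cusps, since the local monodromy of $\LL$ is Galois conjugate to a nontrivial unipotent. This proves (3).
\end{proof}

Put
\[
k=N-2-2d\ge1 .
\]
Translate $\tau$ so that a critical point is $\tau=0$, and center $U$ there. Choose a flat basis $e_1,e_2$ of $\LL\otimes\C$ and scale $Q$ so that
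\[
[Q\omega]=e_1+\phi(\tau)e_2,\qquad \phi(0)=0,\qquad \phi_\tau=\tau^r(1+O(\tau)),\quad r\ge1 .
\]
Let $\eta,\zeta$ be the primitives of the representatives of $e_1,e_2$ that vanish at a finite Weierstrass point. At every finite Weierstrass point, each branch of $\eta$ or $\zeta$ takes a value independent of $\tau$, namely half a period. The integral of $Q\omega$ from $\infty$ to a Weierstrass point is half an absolute or relative period. By Proposition~\ref{prop:Moller}(2), it is a constant combination of $1$ and $\phi$. After adding constants to $\eta$ and $\zeta$, we therefore have
\[
Z\coloneqq\eta+\phi\zeta=\int_\infty Q\omega .
\]
Near $\infty$, these functions are convergent series in $x^{-1/2}$ with holomorphic coefficients, and
\begin{equation}\label{eq:growth}
z\asymp x^{-d-k/2},\qquad Z\asymp x^{-k/2},\qquad \zeta\asymp x^{k/2},\qquad \eta=O(x^{k/2}).
\end{equation}
For $\tau\ne0$, choose a branch of $\sqrt{\phi_\tau}$ and set
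\[
\Psi=\binom\eta\zeta,\qquad Y=\int_\infty\Psi\,dz,\qquad
\ell=\frac{(1,\phi)}{\sqrt{\phi_\tau}},\qquad v=(\ell\Psi)_z=\frac Q{\sqrt{\phi_\tau}} .
\]
The row vector $\ell$ has Wronskian $1$, so $\ell_{\tau\tau}=\mu\ell$ for a function $\mu(\tau)$.

\subsection{The Hessian identity}
Hessians are taken in the coordinates $(z,\tau)$. For symmetric $2$-tensors, let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle H,H\rangle=-\det H$. Define
\begin{equation}\label{eq:Xi}
\Xi=\Hess(\ell\Psi)-\mu\,\ell\Psi\,d\tau^2
=\phi_\tau^{-1/2}\Bigl(\Hess Z-\frac{\phi_{\tau\tau}}{\phi_\tau}\,d\tau\,dZ\Bigr).
\end{equation}

\begin{proposition}\label{prop:identity}
The tensor $\Xi$ and the two entries of $\Hess Y$ are single-valued on $\cX$, and
\[
\langle\Xi,\Hess Y\rangle=0 .
\]
\end{proposition}

\begin{proof}
Take any branch near a finite Weierstrass point, where $z$ and $\Psi$ have values $z_0$ and $\Psi_0$. Then $z_0$ is affine in $\tau$ and $\Psi_0$ is constant. The involution acts by
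\[
z\mapsto2z_0-z,\qquad\Psi\mapsto2\Psi_0-\Psi,\qquad Y\mapsto Y-2\Psi_0(z-z_0).
\]
So it fixes $\Hess Y$ and changes the sign of $\Xi$. These local involutions generate the monodromy over the $x$-line. Both tensors are thus single-valued on $\cX$, and their pairing is $y$ times an entire function of $x$.

Near $\infty$ put $\lambda=k/(2d+k)$. By \eqref{eq:growth}, $\ell\Psi=O(|z|^\lambda)$ and $Y=O(|z|^{1-\lambda})$. Differentiation in $\tau$ preserves these orders, and each term of the pairing contains two $z$-derivatives. The pairing is therefore $O(|z|^{-1})=O(|x|^{N/2-1})$. Since $y\asymp x^{N/2}$, it vanishes.
\end{proof}

\subsection{Differential equations}
Where $v_z\ne0$, we use $(v,\tau)$ as coordinates. A prime denotes $\partial/\partial v$. A dot denotes the vector field $\partial$ that differentiates in $\tau$ at fixed $v$. Put $\varrho=z'=1/v_z$. Since $\Xi(\partial_z,\cdot)=dv$, we have
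\[
\Xi=\varrho\,(dv^2-D\,d\tau^2),\qquad D=\langle\Xi,\Xi\rangle .
\]
By \eqref{eq:growth}, $D$ is a polynomial of degree at most $2d$. We write $D=D_\infty(\tau)v^2+o(v^2)$ at infinity. Finally, put
\[
P=\ell\dot\Psi,\qquad p=\varrho P/v,\qquad M=\tfrac12\dot D\varrho^2+2D\varrho\dot\varrho .
\]

\begin{proposition}\label{prop:system}
There is a function $c(\tau)$ such that
\begin{align}
\ddot z&=(D\varrho)'-\mu v\varrho,\label{eq:z}\\
\varrho\ddot\Psi+2\dot\varrho\dot\Psi&=(D\varrho\Psi')'+\ddot z\,\Psi',\label{eq:Psi}\\
\dot p&=\varrho\ddot z+\tfrac12(D\varrho^2)',\label{eq:first}\\
(Dp)'-\mu vp&=M+c/v^2 .\label{eq:second}
\end{align}
\end{proposition}

\begin{proof}
For any function $F$ we have $\Hess F(\partial,\partial)=\ddot F-F_z\ddot z$. Evaluating $\Xi$ on $\partial$ gives
\begin{equation}\label{eq:E}
E\coloneqq\partial^2(\ell\Psi)-\mu\,\ell\Psi=v\ddot z-D\varrho .
\end{equation}
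Since $(\ell\Psi)'=v\varrho$, the $v$-derivative of \eqref{eq:E} is \eqref{eq:z}. Proposition~\ref{prop:identity} says that $\ddot Y-\Psi\ddot z=D\varrho\Psi'$, and the $v$-derivative of this is \eqref{eq:Psi}.

The definitions give
\[
\ell\Psi'=v\varrho,\quad \ell\ddot\Psi=2\dot P-E,\quad
\dot\ell\Psi'=v\dot\varrho-P',\quad \dot\ell\dot\Psi=E-\dot P,\quad
\dot\ell\ddot\Psi=\dot E-\ddot P-\mu P .
\]
Multiplying \eqref{eq:Psi} by $\ell$ yields $2\,\partial(\varrho P)=v\bigl(2\varrho\ddot z+(D\varrho^2)'\bigr)$, which is \eqref{eq:first}. Now multiply \eqref{eq:Psi} by $\dot\ell$, and use $\varrho\ddot P+2\dot\varrho\dot P=v\ddot p-\ddot\varrho P$. The result is
\[
(D\varrho P'+\ddot zP)'-\mu\varrho P
=v\ddot p-\varrho\dot E-2\dot\varrho E+(vD\varrho\dot\varrho)'+v\ddot z\dot\varrho .
\]
Put $L=(Dp)'-\mu vp=D\varrho(P/v)'+\ddot zP/v$. By \eqref{eq:z}, the left side is $vL'+2L$. By \eqref{eq:first} and \eqref{eq:E}, the right side is $vM'+2M$. So $v^2(L-M)$ is constant on the fibers.
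\end{proof}

We may replace the coordinate $v$ by a local function $s$ of $v$. Write
\[
D\partial_v^2+\mu v\partial_v=D_s\partial_s^2+b_s\partial_s .
\]
By the chain rule, the four equations keep their form with $\varrho=\partial z/\partial s$ and $D_s$ in place of $D$. The terms $\mu v\varrho$ and $\mu vp$ become $b_s\varrho$ and $b_sp$.

Call a curve in $\cX$ that dominates $U$ a \emph{null curve} if $\Xi$ vanishes along it. Along a null curve $dv=0$, so $v$ is constant, and $D$ vanishes at least doubly.

\begin{lemma}\label{lem:curves}
\leavevmode
\begin{enumerate}
\item If $c\not\equiv0$, then $D/c$ is constant along any curve on which $v$ has a simple zero.
\item Along a null curve on which $v$ has a simple critical point with value $v_0$, we have $D=2\mu v_0(v-v_0)+o(v-v_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the residue $\varrho P$ of $p$ at $v=0$ is constant by \eqref{eq:first}. The double poles in \eqref{eq:second} give $D\varrho P=-c$. In (2), $\partial$ is holomorphic and $\varrho\asymp(v-v_0)^{-1/2}$. Compare the polar terms in \eqref{eq:z}.
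\end{proof}

A tensor $H_i$ orthogonal to $\Xi$ is determined by its \emph{components} $q_i=H_i(\partial_z,\partial_z)$ and $P_i=H_i(\partial_z,\partial)$, because $H_i(\partial,\partial)=q_iD\varrho^2$. For two such tensors,
\[
\langle H_1,H_2\rangle=P_1P_2-q_1q_2D\varrho^2,
\qquad\text{and we put}\quad [H_1,H_2]=\varrho(q_1P_2-q_2P_1).
\]
The Jacobian of the binary quadratic forms $H_1,H_2$ is a constant multiple of $[H_1,H_2]\,\Xi$. Hence \emph{if $H_1,H_2$ are holomorphic, then $[H_1,H_2]$ can have poles only along null curves}. Set
\[
H=\ell\Hess Y,\qquad H^*=\dot\ell\Hess Y,\qquad G=\langle H,H\rangle=P^2-v^2D\varrho^2 .
\]

\begin{lemma}\label{lem:Gram}
Let $\lambda(\tau)$ be a row vector, and let $H_\lambda=\lambda\Hess Y$ have components $q,P_\lambda$. Then
\begin{equation}\label{eq:star}
[H_\lambda,H_{\dot\lambda}]=\tfrac12\langle H_\lambda,H_\lambda\rangle'+q^2\,\partial\bigl(\varrho P_\lambda/q-p\bigr).
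\end{equation}
Moreover,
\begin{equation}\label{eq:G}
\tfrac12G'=[H,H^*],\qquad \tfrac12\,dG\wedge d\tau=d\eta\wedge d\zeta,\qquad
\tfrac12\dot G+\langle H,H^*\rangle=c .
\end{equation}
\end{lemma}

\begin{proof}
We have $q\varrho=\lambda\Psi'$ and $P_\lambda=\lambda\dot\Psi$. By \eqref{eq:Psi}, the components $q_1,P_1$ of $H_{\dot\lambda}$ satisfy
\[
\varrho q_1=\partial(q\varrho)-P_\lambda',\qquad
\varrho P_1=\varrho\dot P_\lambda+2\dot\varrho P_\lambda-(D\varrho^2q)'-\ddot z\,q\varrho .
\]
Substituting these and using \eqref{eq:first} gives \eqref{eq:star}. The case $\lambda=\ell$ is the first identity in \eqref{eq:G}. The second follows because $\ell$ has Wronskian $1$. For the third, the formulas in the proof of Proposition~\ref{prop:system} give
\[
\tfrac12\dot G+\langle H,H^*\rangle=P(v\ddot z-D\varrho)+vD\varrho P'-v^2M=v^2(L-M).\qedhere
\]
\end{proof}

In particular, $G_x/v_x$ has poles only along null curves.

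\subsection{Expansion at infinity}

\begin{lemma}\label{lem:infinity}
There are constants $p_0\ne0$ and $p_j$ such that
\begin{equation}\label{eq:p}
p=p_0v^{-3}\Bigl(1+\sum_{0<j<k}p_jv^{-j/d}+O(x^{-k})\Bigr),
\end{equation}
and $p_j=0$ unless $2d$ divides $rj$. Furthermore,
\begin{equation}\label{eq:c}
c=-p_0(D_\infty+\mu),\qquad \deg(D-D_\infty v^2)\le2d-\min(k,2d/r).
\end{equation}
The polynomial $G$ has degree $k$, and its leading coefficient is $\phi_\tau$ times a unit on $U$.
\end{lemma}

\begin{proof}
We have $P=(\dot Z-\phi_\tau\zeta)/\sqrt{\phi_\tau}$ and $\varrho^2\asymp v^{-4}x^{-k}$. Thus $G\sim\phi_\tau\zeta^2$, and
\[
v^3p=-\zeta Q^2/Q_z+O(x^{-k}).
\]
The function $\zeta Q^2/Q_z$ is a power series in $Q^{-1/d}$. Its coefficients are holomorphic at $\tau=0$, and its constant term is nonzero. The right side of \eqref{eq:first} is $O(v^{-3}x^{-k})$, so the coefficients in \eqref{eq:p} are constant. The coefficient of $Q^{-j/d}$ is then a constant times $p_j\phi_\tau^{j/2d}$. It is holomorphic only if $p_j=0$ or $2d\mid rj$.

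Put $j_0=\min(k,2d/r)$. Since $M=O(v^{-2}x^{-k})$, equation \eqref{eq:second} reads
\[
(Dp)'=(\mu p_0+c)v^{-2}+O(v^{-2}x^{-j_0}).
\]
Integrating from infinity gives \eqref{eq:c}.
\end{proof}

\section{The fiber over a critical point}\label{sec:critical}

We now let $\tau\to0$. Write $Q_0$ for $Q$ at $\tau=0$, and $W$ for the first entry of $Y$, so that $W_z=\eta$. On a function of $(x,\tau)$,
\begin{equation}\label{eq:partial}
\tau\partial=\tau\frac{\partial}{\partial\tau}\Big|_x+\frac r2\,Q_0\frac d{dQ_0}+O(\tau).
\end{equation}

\begin{lemma}\label{lem:poles}
As $\tau\to0$,
\[
\tau^2\mu\to\mu_*\coloneqq\frac{r(r+2)}4,\qquad \tau^2D_\infty\to\frac{r^2}4,\qquad
\tau^2c\to c_*\coloneqq-\frac{r(r+1)}2p_0 .
\]
The polynomial $\tau^{r+1}(D-D_\infty v^2)$ is holomorphic at $\tau=0$. Its value there is
\[
\fe=r(Q_z\eta_\tau-Q_0Q_\tau)+\mathrm{const}\cdot Q_0^2 .
\]
We have $G=G_0(\tau)+\wp$, where $\wp$ is holomorphic and $\tau G_0\to rp_0$. Finally,
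\begin{equation}\label{eq:MA}
\eta_\tau^2-\eta_zW_{\tau\tau}=rp_0\,\tau^{r-1}(1+O(\tau)).
\end{equation}
\end{lemma}

\begin{proof}
The limit of $\tau^2\mu$ is immediate. By \eqref{eq:Xi},
\[
\phi_\tau D=\Bigl(Q_\tau-\frac{\phi_{\tau\tau}}{2\phi_\tau}Q\Bigr)^2-Q_z\Bigl(Z_{\tau\tau}-\frac{\phi_{\tau\tau}}{\phi_\tau}Z_\tau\Bigr).
\]
This gives the statements on $D$, and \eqref{eq:c} gives the limit of $\tau^2c$.

By \eqref{eq:G}, the derivative $G_x$ is holomorphic at $\tau=0$. So $G=G_0+\wp$ with $G_0$ meromorphic and $\wp$ holomorphic. Since $\dot\ell=-\frac{\phi_{\tau\tau}}{2\phi_\tau}\ell+(0,\sqrt{\phi_\tau})$, the function $\langle H,H^*\rangle+\frac{\phi_{\tau\tau}}{2\phi_\tau}G$ is holomorphic. The last identity in \eqref{eq:G} becomes
\[
\tfrac12\dot G_0-\frac{\phi_{\tau\tau}}{2\phi_\tau}G_0=c+O(1/\tau).
\]
Hence $G_0$ has a simple pole with residue $-2c_*/(r+1)=rp_0$. The left side of \eqref{eq:MA} is $-\det\Hess W=\phi_\tau G+O(\phi)$.
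\end{proof}

The tensor $\tau\sqrt{\phi_\tau}\,\Xi$ is holomorphic and equals $-r\,d\tau\,d\eta$ at $\tau=0$. So a null curve meets $X_0$ only at points where $d\eta=0$, and these are zeros of $Q_0$.

\subsection{Simple critical points}

\begin{lemma}\label{lem:simple}
Suppose that $r=1$. Then there is no null curve. If $Q_0$ vanishes to order $m\geq1$ at a point of $X_0$, then $\fe$ vanishes there to order exactly $m-1$. Moreover,
\[
\sum_{Q_0=0}\Res\frac{dQ_0}{Q_0\,\fe}\ne0 .
\]
\end{lemma}

\begin{proof}
At $\tau=0$, equation \eqref{eq:MA} and its $z$-derivative read
\[
\eta_\tau^2-Q_0W_{\tau\tau}=p_0,\qquad 2\eta_\tau Q_\tau=Q_zW_{\tau\tau}+Q_0\eta_{\tau\tau}.
\]
Thus $\eta_\tau\ne0$ at a zero of $Q_0$, and $Q_\tau$ vanishes there to order at least $m-1$. This proves the first two claims. Writing $\kappa$ for the constant in $\fe$, we have
\[
\frac{\eta_\tau\,dz}{Q_0}-\frac{p_0\,dQ_0}{Q_0\,\fe}
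=\frac{Q_zW_{\tau\tau}-Q_\tau\eta_\tau+\kappa Q_0\eta_\tau}{\fe}\,dz .
\]
The right side is holomorphic at the zeros of $Q_0$. The function $\eta_\tau/Q_0=Z_\tau/Q_0$ on $X_0$ has no pole at infinity. It has additive periods $-\mathbf b$, as one sees by differentiating $\eta(z+a+b\tau,\tau)=\eta(z,\tau)+\mathrm{const}$. By Riemann's bilinear relation, the sum of the residues of $\eta_\tau\,dz/Q_0$ is a nonzero multiple of the intersection number of $\mathbf a$ and $\mathbf b$.
\end{proof}

\subsection{Multiple critical points}
In the rest of this section, $r\ge2$. We use the monic Chebyshev polynomials
\[
T_n(2\cos\theta)=2\cos n\theta,\qquad U_n(2\cos\theta)=\frac{\sin(n+1)\theta}{\sin\theta}.
\]

\begin{proposition}\label{prop:model}
Every zero of $Q_0$ on $X_0$ has order $r$. Near such a zero, choose a local coordinate $w$ with $Q_0=w^r$. There is a constant $\gamma\ne0$ such that, at fixed $\xi=w/\sqrt{\gamma\tau}$,
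\[
v\to v_*=\gamma^{r/2}U_r(\xi),\qquad
\tau^2D\to D_*=\tfrac14(\xi^2-4)\Bigl(\frac{dv_*}{d\xi}\Bigr)^2 .
\]
Also $\fe=-r\gamma\,w^{2r-2}+O(w^{2r-1})$.
\end{proposition}

\begin{proof}
Subtract constants so that $z$ and $\eta$ vanish at the given point. Let $m-1$ be the order of $Q_0$ there, and put $a=(r+1)/2$ and $b=a/m$. Let $z_1(\tau),\dots,z_{m-1}(\tau)$ be the nearby zeros of $\eta_z$, as Puiseux series. The derivative of $\eta(z_i(\tau),\tau)$ is $\eta_\tau$. So \eqref{eq:MA} gives
\[
\eta(z_i,\tau)\sim\pm\kappa\tau^a,\qquad a^2\kappa^2=rp_0 .
\]
We claim that $z_i-z_1=O(\tau^b)$. Otherwise, rescaling by the largest difference gives in the limit a polynomial with two distinct critical points and only one critical value, which is impossible. Hence
\[
\tau^{-a}\eta(z_1+\tau^b\xi,\tau)\to F(\xi),
\]
where $F$ is a polynomial of degree $m$ with critical values in $\{\pm\kappa\}$.

Let $J$ be the right side of \eqref{eq:MA}. Solving for $W_{\tau\tau}$ and differentiating gives $\eta_{\tau\tau}=\partial_z\bigl((\eta_\tau^2-J)/\eta_z\bigr)$. Translating $z$ by $z_1(\tau)$ adds only the term $-\eta_z\,d^2z_1/d\tau^2$ to the left side. The other terms are $O(\tau^{a-2})$, so this one is too. In the limit,
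\[
a^2\frac d{d\xi}\Bigl(\frac{F^2-\kappa^2}{F_\xi}\Bigr)=a(a-1+2b)F+(\text{linear in }\xi)\,F_\xi .
\]
Evaluate at a zero of $F_\xi$ of order $j$. We obtain
\[
\frac1{j+1}+\frac1{r+1}=\frac12+\frac1m .
\]
All zeros of $F_\xi$ therefore have the same order, so $j$ divides $m-1$. The solutions with $j,r\ge2$ are
\[
(j,r,m)=(2,2,6),\ (2,3,12),\ (2,4,30),\ (3,2,12),\ (4,2,30),
\]
and in none of them does $j$ divide $m-1$. So $j=1$, $m=r+1$ and $b=1/2$.

Now $F^2-\kappa^2$ is $F_\xi^2$ times a quadratic polynomial with distinct roots. Thus $F$ is a multiple of $T_{r+1}$ after an affine change of variable. The mean of the $z_i$ is holomorphic in $\tau$, hence $O(\tau)$, so no translation is needed. Since $\phi\zeta=O(\tau^{r+1})$ is negligible, this gives $v_*$.

Both $z/(\sqrt\tau\,\xi)$ and $\ell\Psi/(\sqrt\tau\,T_{r+1}(\xi))$ tend to constants. Substitute in \eqref{eq:E} and use the equation
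\begin{equation}\label{eq:Cheb}
(\xi^2-4)T_n''+\xi T_n'=n^2T_n ,
\end{equation}
in which primes denote $d/d\xi$. This gives $D_*$. The formula for $\fe$ follows from
\[
\tfrac14(\xi^2-4)(dU_r/d\xi)^2-\tfrac14r^2U_r^2=-r\xi^{2r-2}+\text{lower terms}.\qedhere
\]
\end{proof}

We call the region where $\xi$ is bounded a \emph{cluster}. In each cluster, $v$ has $r$ simple zeros and $r-1$ simple critical points. If $r$ is even, one critical curve tends to $\xi=0$, and we call it \emph{central}.

\begin{lemma}\label{lem:null}
Every non-central critical curve in a cluster is a null curve.
\end{lemma}

\begin{proof}
Give $z$ weight $1/2$ and $\tau$ weight $1$. The initial form of $\eta$ is a multiple of $\tau^{(r+1)/2}T_{r+1}(\xi)$. Subtract a constant from $\zeta$, and let $\tau^{n/2}\zeta_*(\xi)$ be its initial form. In the coordinate $\xi$, the limit of \eqref{eq:Psi} says that $\zeta_*$ solves \eqref{eq:Cheb}. So $\zeta_*$ is a multiple of $T_n$. After subtracting a multiple of $\eta$ from $\zeta$, we may assume $n\ne r+1$. The initial form of $d\eta\wedge d\zeta$ is then proportional to $\sin((n-r-1)\theta)/\sin\theta$, where $\xi=2\cos\theta$.

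Suppose that a critical curve is not null. By Lemma~\ref{lem:Gram}, $d\eta\wedge d\zeta$ vanishes along it. Its limit is therefore a critical point $2\cos\theta$ of $U_r$ with $\theta\in\pi\Q\cap(0,\pi)$. The condition for a critical point is
\[
r\sin(r+2)\theta=(r+2)\sin r\theta .
\]
If both sines vanish, then $\theta=\pi/2$. Otherwise, up to a root of unity, $(r+2)/r$ is a quotient $(1-\epsilon_1)/(1-\epsilon_2)$ with roots of unity $\epsilon_i\ne1$. At a place above a prime $l$, the valuation of $1-\epsilon_i$ lies in $[0,1/(l-1)]$. This forces $(r+2)/r=2$, so $r=2$. The only critical point of $U_2$ is $0$. In both cases the curve is central.
\end{proof}

If $r$ is odd, no zero of $Q_0$ is a Weierstrass point, and we take $w=Q_0^{1/r}$, which is a polynomial. If $r$ is even, we take $w=\sqrt\Pi$, where $\Pi$ is a polynomial with $\Pi^{r/2}=Q_0$. In both cases $\Pi=w^2$ is a polynomial of degree $2d/r$.

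\begin{lemma}\label{lem:equal}
With this choice of $w$, the constant $\gamma$ is the same in all clusters.
\end{lemma}

\begin{proof}
Let $Q_0$ have $n_1$ distinct roots that are not roots of $f$, and $n_2$ that are. Then $2d/r=2n_1+n_2$. Let $n_0$ of the first $n_1$ clusters contain a critical curve that is not null. The polynomial $v$ also has $n_1+n_2-1$ critical points outside the clusters, counted with multiplicity, and these lie on no null curve. Since $G_x/v_x$ has poles only along null curves,
\[
k\ge n_0+n_1+n_2 .
\]
By Proposition~\ref{prop:model}, $\mathfrak r=\fe/\Pi^{r-1}$ is a polynomial whose value at each root of $Q_0$ is the corresponding $-r\gamma$. By \eqref{eq:c},
\[
\deg\mathfrak r\le\max(0,2d/r-k)\le n_1-n_0 .
\]
It suffices to show that $\mathfrak r_x$ vanishes at the remaining $n_1-n_0$ roots, for then $\mathfrak r$ is constant.

In such a cluster, all critical curves are null. Expand at fixed $\xi$:
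\[
v=v_*+\sqrt\tau\,v_1+O(\tau),\qquad \tau^2D=D_*+\sqrt\tau\,D_{1/2}+O(\tau).
\]
As $Q_0=w^r$, the polynomial $v_1(\xi)$ has degree at most $r-1$. The critical values of $v$ are constant, so $v_1$ vanishes at the $r-1$ critical points of $v_*$. Hence $v_1$ is a multiple of $dv_*/d\xi$. Adding a multiple of $\tau$ to $w$, we may assume $v_1=0$.

By Lemma~\ref{lem:poles}, $D_{1/2}(\xi)$ then has degree at most $2r-1$. Its top coefficient is a nonzero multiple of the coefficient of $w^{2r-1}$ in $\fe$. It vanishes doubly at the $r-1$ critical points of $v_*$, because $D$ vanishes doubly on null curves. It vanishes at the $r$ zeros of $v_*$, by Lemma~\ref{lem:curves}(1). Since $3r-2>2r-1$, we get $D_{1/2}=0$. So $\mathfrak r_x$ vanishes at this root.
\end{proof}

Multiply $e_1,e_2$ by a common constant so that $\gamma=1$. Define the polynomial $A$ by $U_r(\xi)=A(\xi)$ for odd $r$, and by $U_r(\xi)=A(\xi^2)$ for even $r$. Put $u_0=w/\sqrt\tau$ for odd $r$, and $u_0=\Pi/\tau$ for even $r$.

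\begin{lemma}\label{lem:decomposition}
For small $\tau\ne0$, there is a polynomial $u$, asymptotic to $u_0$, with $v=A(u)$.
\end{lemma}

\begin{proof}
Where $u_0$ is bounded, $v-A(u_0)\to0$ uniformly. Where $u_0$ is large, $v/A(u_0)$ is close to $1$. So $A^{-1}\circ v$ has a holomorphic branch close to $u_0$ on the $x$-plane, except possibly near the points where $u_0$ is a critical point of $A$. Near such a point, $v$ has a simple non-central critical point. By Lemma~\ref{lem:null}, its critical value is constant, and so equals that of $A$. The difference between $v$ and this value is locally a square, so the branch extends. It is entire and has polynomial growth.
\end{proof}

From now on, $\xi$ denotes $u$ for odd $r$ and $\sqrt u$ for even $r$. Then $v=U_r(\xi)$ exactly, and $D_*=\frac14(\xi^2-4)(dv/d\xi)^2$ is a polynomial in $u$.

\section{Regular polygons}\label{sec:polygons}

\subsection{Separation of variables}
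Suppose that $r=1$. By \eqref{eq:c}, $D=D_\infty v^2+cR$ with $\deg R\le\max(0,2d-k)$, and $\fe=c_*R|_{\tau=0}$. If $k\ge2d$, Lemma~\ref{lem:simple} shows that $\fe$ is a nonzero constant and that the zeros of $Q_0$ are simple. Lemma~\ref{lem:curves}(1) shows that $R$ is independent of $\tau$. In this case we scale $e_1,e_2$ so that $\tau^2D\to D_*=\frac14(v^2-4)$, and we put $w=Q_0$, $\Pi=w^2$ and $\xi=u=v$.

\begin{proposition}\label{prop:cases}
One of the following holds.
\begin{enumerate}
\item[(A)] With $h=c/c_*$, we have $D=hD_*$ and $\mu=h\mu_*$.
\item[(B)] We have $r\le2$ and $d\le k\le2d$, there is no null curve, and
\[
D=D_\infty v^2+D_1(\tau)v+cR,\qquad \deg R\le2d-k .
\]
If $r=1$, then $D_1=0$. If $r=2$ or $k=2d$, then $R$ is a constant.
\end{enumerate}
\end{proposition}

\begin{proof}
If there is no null curve, then $G_x/v_x$ is a polynomial, so $k\ge d$. Thus (B) holds when $r=1$ and $k\le2d$. In the remaining cases, put
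\[
\cE=D-hD_*,\qquad \delta=\mu-h\mu_* .
\]
The polynomial $\cE$ has degree at most $2d$. By \eqref{eq:c}, $\cE=-\delta v^2+o(v^2)$ at infinity. By Lemma~\ref{lem:curves}(1), it vanishes at the $d$ simple zeros of $v$. It vanishes doubly along each null curve. There, Lemma~\ref{lem:curves}(2) and its limit as $\tau\to0$ give
\begin{equation}\label{eq:nullE}
\cE=2\delta v_0(v-v_0)+o(v-v_0),\qquad v_0\ne0 .
\end{equation}

\emph{Suppose $r\ge3$.} Let $n=\deg A\ge2$ and $e=d/n$. The $(n-1)e$ zeros of $(dA/du)(u)$ lie on null curves. So $\cE$ has at least $(3n-2)e$ zeros, and degree at most $2ne$. If $n\ge3$, then $\cE=0$ and $\delta=0$. If $n=2$, then $\cE=-\delta v(v-v_0)$, and \eqref{eq:nullE} gives $\delta=0$. Hence (A) holds.

\emph{Suppose $r=2$.} Let $n_3$ of the critical points of the polynomial $v$ lie on null curves. Then $k\ge d-n_3$. By \eqref{eq:c}, the polynomial $\cE/v+\delta v$ has degree at most $n_3$, and its $x$-derivative vanishes at these $n_3$ points. So
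\begin{equation}\label{eq:Equad}
\cE=-\delta v^2+\kappa(\tau)v .
\end{equation}
If there is a null curve, then $v_0=-1$ and $\cE=-\delta v(v+1)$. Again \eqref{eq:nullE} gives (A). If there is none and $k\le2d$, then (B) holds.

\emph{It remains to treat $r\le2$ and $k>2d$.} Equation \eqref{eq:Equad} holds for $r=1$ as well. Write $D=D_\infty v^2+D_1v+D_0$. By \eqref{eq:p}, the coefficients of $v^{-3}$ and $v^{-4}$ in \eqref{eq:second} give
\[
2(D_1+p_dD_\infty)+p_d\mu=0,\qquad 3(D_0+p_dD_1+p_{2d}D_\infty)+p_{2d}\mu=0 .
\]
These linear relations also hold for $(D_*,\mu_*)$, by passing to the limit. That pair is $(\frac14v^2-1,\frac34)$ for $r=1$ and $(v^2-2v-3,2)$ for $r=2$. So $(p_d,p_{2d})$ is $(0,2)$ or $(1,3)$. The same relations for $(\cE,\delta)$ give $2\kappa=p_d\delta$ and $(3p_d^2-4p_{2d})\delta=0$. Hence $\delta=\kappa=0$, which is (A).
\end{proof}

\subsection{Integration in case (A)}

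\begin{proposition}\label{prop:polygon}
In case \textup{(A)}, there is a polynomial $u_1$ on $X_0$ such that $\omega=du_1/\sqrt{F(u_1)}$, where
\[
F(u_1)=\kappa_1u_1^n+\kappa_0\quad\text{or}\quad F(u_1)=u_1(\kappa_1u_1^n+\kappa_0),\qquad \kappa_0\kappa_1\ne0 .
\]
\end{proposition}

\begin{proof}
Put $\xi=2\cosh s$ and $\epsilon=\frac12\sqrt h$, and define $t$ by $dt=\epsilon\,d\tau$. The differential equation of $U_r$ shows that
\[
D\partial_v^2+\mu v\partial_v=\epsilon^2(\partial_s^2+2\coth s\,\partial_s).
\]
We use Proposition~\ref{prop:system} in the coordinates $(s,t)$, so that $\varrho=z_s$. Put
\[
S=\frac{\epsilon\varrho^2}{\sinh^2s}=\frac{4\epsilon}{\xi_z^2},\qquad \tilde p=\frac p{\sinh^2s}.
\]
Since $c/\epsilon^2$ is constant, \eqref{eq:first} and \eqref{eq:second} become $\tilde p_t=S_s$ and $\tilde p_s=S_t+(\text{a function of }s)$. Hence $S_{tt}=S_{ss}$. The $s$-derivative of \eqref{eq:z} shows that $\chi=\sqrt S$ satisfies $\chi_{tt}-\chi_{ss}=V(t)\chi$ for some function $V$. Together these give
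\[
S=F_1(s+t)-F_2(s-t),\qquad S_s^2-S_t^2=4V(t)S^2 .
\]

In a cluster, $\xi$ is a local coordinate on $X_\tau$ near the circle $|\xi|=2$. So $S$ is even about $s=0$ and about $s=\pi i$. It is not constant in $s$, because $\xi_z^2=f\xi_x^2$ is unbounded. Evenness then shows that neither $F_i$ is constant. Write the derivative of $F_i$ as $\Phi_i(F_i)$. The function $\Phi_1\Phi_2/(F_1-F_2)^2=-V(t)$ is independent of $s$. Its logarithmic derivative gives
\[
(F_1-F_2)\Bigl(\frac{d\Phi_1}{dF_1}+\frac{d\Phi_2}{dF_2}\Bigr)=2(\Phi_1-\Phi_2).
\]
Here $F_1,F_2$ are independent variables. Differentiating twice in $F_i$ shows that $\Phi_i$ is a polynomial of degree at most two. Setting $F_1=F_2$ shows that $\Phi_1=\Phi_2$. The degree is exactly two, since otherwise $S_s/S$ would be constant, contrary to evenness.

Solving this Riccati equation, we may write $F_i=\kappa\,(\log\psi_i)'+\kappa'$. Here $\kappa,\kappa'$ are constants independent of $i$, primes on $\psi_i$ denote ordinary derivatives, and $\psi_1,\psi_2$ solve one equation $\psi''=\frac14\nu^2\psi$ with $\nu\in\C$. Then
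\[
\frac1S=\frac{\psi_1(s+t)\,\psi_2(s-t)}{\kappa(\psi_1'\psi_2-\psi_1\psi_2')} .
\]
The denominator depends only on $t$. The numerator is the sum of a function of $t$ and a function $\Theta(s)$ with $\Theta_{sss}=\nu^2\Theta_s$. The function $\Theta$ is nonconstant, even and $2\pi i$-periodic. So we may take $\nu$ to be a positive integer, and $\Theta$ is affine in $\cosh\nu s$. Thus
\[
\xi_z^2=\kappa_1(\tau)T_\nu(\xi)+\kappa_0(\tau).
\]

Multiply by $\tau$ and let $\tau\to0$ at general points. Since $\sqrt\tau\,\xi\to w$, we obtain $w_z^2=\kappa_1w^\nu+\kappa_0$ on $X_0$, with new constants. Here $\kappa_0\ne0$ because $w$ is a local coordinate at its zeros, and $\kappa_1\ne0$ because $w_z^2$ is unbounded. If $w$ is a polynomial, take $u_1=w$. Otherwise $\nu$ is even, since $w_z^2=\Pi_z^2/4\Pi$ is rational in $x$, and we take $u_1=\Pi$.
\end{proof}

\section{Covers of genus two}\label{sec:two}

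In this section we assume case (B), and we put $k'=2d-k$. Our goal is the following.

\begin{proposition}\label{prop:two}
In case \textup{(B)}, either $k=d$ or $k=2d$, and $\omega=dv/\sqrt{F(v)}$ for a polynomial $F$ of degree $5$ or $6$.
\end{proposition}

\subsection{A second tensor}
We use $p_d$ from \eqref{eq:p}, and set $p_d=0$ if $k=d$. Note that $p_d=0$ if $r=1$. Define
\[
\beta=\frac{p_d-v}{p_0}+\frac Rv,\qquad \widetilde H=\beta H+\frac{2\,d\tau\,dv}v .
\]
This tensor is orthogonal to $\Xi$. Its components are $v\beta$ and $\widetilde P=\beta P+1/(v\varrho)$, so $[H,\widetilde H]=1$.

\begin{lemma}\label{lem:frame}
The tensor $\widetilde H$ is holomorphic. The functions
\[
G_1=\langle H,\widetilde H\rangle,\qquad G_2=\langle\widetilde H,\widetilde H\rangle,\qquad B=\tfrac12G'
\]
are polynomials with $\deg G_1\le d$, $\deg G_2\le k'$ and $\deg B=k-d$. There are functions $\alpha(\tau)$ and $\varkappa(\tau)$ such that
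\begin{gather}
G_1^2-GG_2=D,\qquad v_z^2=v^2(G_2-2\beta G_1+\beta^2G),\label{eq:disc}\\
\tfrac12\dot G+\alpha G+BG_1=c,\label{eq:transport}\\
G_2B'+B\bigl(\tfrac12G_2'-\dot\beta\bigr)=-\varkappa .\label{eq:ODE}
\end{gather}
\end{lemma}

\begin{proof}
Poles of $\widetilde H$ can occur only along $v=0$. By \eqref{eq:c}, we have $cv\beta=D+\mu v^2+\kappa(\tau)v$. The last term contributes a multiple of $H$, so we may omit it when checking holomorphy. At a general point of a component of $v=0$, the field $\partial$ is holomorphic. So are $D\varrho=-\Xi(\partial,\partial)$, $P$, $v\varrho$ and $\dot\varrho/\varrho$, and hence $M/\varrho$. Equation \eqref{eq:second} gives
\[
c\widetilde P=\partial_z(D\varrho P)-vM/\varrho,\qquad
c\widetilde H(\partial,\partial)=(D\varrho)^2+\mu v\,(v\varrho)(D\varrho).
\]
Thus $\widetilde H$ is holomorphic. As there is no null curve, $B=[H,H^*]$ and $\alpha=[H^*,\widetilde H]$ are holomorphic too.

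Measure the size of a tensor with components $q_i,P_i$ at infinity by $|q_iv\varrho|+|P_i|$. Then $H$ and $H^*$ have size $O(x^{k/2})$. Since $k\le2d$, \eqref{eq:p} reads $v^3p=p_0(1+p_d/v+O(x^{-k}))$. Hence
\[
\varrho\widetilde P=v\beta p+1/v=O(v^{-1}x^{-k}),
\]
and $\widetilde H$ has size $O(x^{k'/2})$. This gives the degree bounds. It also shows that $\alpha$ is bounded, and so independent of $x$.

The identities \eqref{eq:disc} follow from $[H,\widetilde H]=1$ and the definition of $\widetilde H$. We have $H^*=\alpha H+B\widetilde H$, so \eqref{eq:transport} follows from \eqref{eq:G}. Finally, take $\lambda=\dot\ell-\alpha\ell$ in \eqref{eq:star}. Then
\[
H_\lambda=B\widetilde H,\qquad H_{\dot\lambda}=\varkappa H-\alpha H_\lambda,\qquad \varkappa=\mu-\dot\alpha-\alpha^2,
\]
and $\varrho P_\lambda/q-p=1/(v^2\beta)$. So $-\varkappa B=\frac12(B^2G_2)'-B^2\dot\beta$, which is \eqref{eq:ODE}.
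\end{proof}

\subsection{The possible degrees}

\begin{lemma}\label{lem:degrees}
If $k>d$, then $G_2\ne0$ and $k=2d$.
\end{lemma}

\begin{proof}
We compare lowest-order terms in $\tau$, at a general value of $x$. By Lemma~\ref{lem:poles} and \eqref{eq:partial},
\[
\beta G\sim-\frac r\tau\,v,\qquad \frac P{v\varrho}\sim\frac{\dot z}\varrho\sim\frac r{2\tau}\,v,
\qquad\text{so}\qquad G_1=\beta G+\frac P{v\varrho}\sim-\frac r{2\tau}\,v .
\]

\emph{Step 1: the polynomial $G_2$.} Complete the square to write $D=\Lambda^2+D_2$. Here $\Lambda$ is affine in $v$, $\Lambda\sim-\frac r{2\tau}v$, and $\deg D_2\le k'<d$. For $r=1$ we have $D_2=cR$ and $\tau^2D_2\to\fe\ne0$. For $r=2$ we have $\tau^2D_2\to-4$, because $D_*=(v-1)^2-4$. Put $\Delta=G_2+D_2/G_0$, a polynomial of degree less than $d$. By \eqref{eq:disc},
\[
(G_1-\Lambda)(G_1+\Lambda)=G_0\Delta+\wp\,G_2 .
\]
The lowest-order coefficient of the left side is divisible by $Q_0$. If $\tau\Delta\not\to0$, then $G_0\Delta$ dominates the right side, and its lowest-order coefficient is nonzero of degree less than $d$. This is impossible. Hence $\tau G_2$ tends to a nonzero polynomial $g_2$. For $r=2$, it is a constant. For $r=1$, we have $c_*=-p_0$, so
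\[
g_2=-\fe/p_0=R|_{\tau=0} .
\]

\emph{Step 2: the polynomial $B$.} Normalize $\wp$ to vanish at $x=0$, and write $\wp\sim\tau^aV(x)$ with $V$ nonconstant. The double poles in \eqref{eq:transport} give $\tau\alpha\to-r/2$. By \eqref{eq:transport}, the function $\frac12\dot\wp+\alpha\wp+BG_1$ is independent of $x$. Its coefficient of $\tau^{a-1}$ is
\[
\frac12\Bigl(aV+\frac r2Q_0\frac{dV}{dQ_0}\Bigr)-\frac r2V-\frac r4Q_0\frac{dV}{dQ_0}=\frac{a-r}2V .
\]
So $a=r$. By Lemma~\ref{lem:infinity}, $\deg V=k$. Therefore $B\sim\frac12\tau^{3r/2}V_1$, where $V_1=dV/dQ_0$ is a polynomial of degree $k-d\ge1$.

\emph{Step 3: equation \eqref{eq:ODE}.} We have $\dot\beta=\dot R/v$. For $r=1$, both $\frac12G_2'$ and $\dot\beta$ equal $\frac12\tau^{-1/2}\,dg_2/dQ_0+o(\tau^{-1/2})$. For $r=2$, we have $\dot\beta=0$ and $G_2'=o(1)$. In both cases the second term of \eqref{eq:ODE} is $o(\tau^{2r-1})$, whereas the first is asymptotic to $\frac12\tau^{2r-1}g_2\,dV_1/dQ_0$. Hence
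\[
g_2\,dV_1=\kappa\,dQ_0
\]
for a constant $\kappa\ne0$.

If $r=2$, then $V_1$ is affine in $Q_0$, so $k=2d$. If $r=1$, then $dQ_0/(Q_0\fe)$ is a constant multiple of $dV_1/Q_0$. When $k<2d$, this form is holomorphic at $x=\infty$, so its residues at the zeros of $Q_0$ add up to zero. This contradicts Lemma~\ref{lem:simple}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Suppose that $k=d$. Then $B$ is nonzero and independent of $x$, so $G$ is affine in $v$. By \eqref{eq:transport}, so is $G_1$. By \eqref{eq:disc}, $GG_2+cR$ is quadratic in $v$. Since $\deg R\le d=\deg G$, division by $G$ shows that $G_2$ is affine in $v$. Then $R$ is affine in $v$ as well.

Suppose that $k=2d$. Then $\dot\beta=0$, and $G_2$ is nonzero and independent of $x$. By \eqref{eq:ODE}, $B$ is affine in $v$, so $G$ is quadratic in $v$. By \eqref{eq:transport}, $G_1$ is a rational function of $v$.

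In both cases, \eqref{eq:disc} shows that the polynomial $v_z^2=fv_x^2$ is a rational function of $v$. It is therefore a polynomial $F(v)$, of degree $(N+2d-2)/d=4+k/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
By Propositions~\ref{prop:cases}, \ref{prop:polygon} and~\ref{prop:two}, some surface on $C$ carries a polynomial $u$ with $fu_x^2=F(u)$. After rescaling, $F$ has degree $5$ or $6$, or is $x^n-1$, or is $x(x^n-1)$. The roots of $F$ are simple, since $\omega=du/\sqrt{F(u)}$ is holomorphic. The map $(x,y)\mapsto(u,u_xy)$ is a translation cover of $(y^2=F(x),dx/y)$. It is unramified away from $x=\infty$, because $\omega$ has no other zeros.

If the base had genus one, it would be covered with branching over at most two points. These are the points at infinity, whose difference is torsion for the two special families of polynomials $F$. Then $C$ would be arithmetic. So the base has genus at least two, and the cover is branched only over its zeros. By \cite{GJ}, the base is a Veech surface with trace field $K$. For even $n$, the surface $y^2=x^n-1$ covers $y^2=x(x^{n/2}-1)$ by $x\mapsto x^2$. This leaves the surfaces in the statement, whose polygon models are those of \cite{Vee89,Vee92}.
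\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:primitive}]
A primitive curve is non-arithmetic, and for it the cover in Theorem~\ref{thm:classification} has degree one. The polygon surfaces of genus $g$ are the three listed in (1), and they are primitive \cite{Hoo}. Their trace fields are $\Q(\cos(\pi/n))$, with $n=2g+1$, $2g$ and $2g+1$ respectively. This field has degree $\varphi(2n)/2$, which gives (2). By \cite[Theorem~1.1]{Api19}, every orbit in these components is closed, dense, or contained in a locus of branched covers. So (3) follows from (1).
\end{proof}

\end{document}
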